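# Every growth rate, entropy and spectral radius occurs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the exponential growth rates of $m$-generated groups fill the interval $[1,2m-1]$, and that the spectral radii of $k$-regular Cayley graphs fill $[2\sqrt{k-1}/k,\,1]$. We also prove that the asymptotic entropies of a random walk on the quotients of a free group fill the whole allowed interval, which answers a question of Tamuz and Zheng. Corresponding results hold for the quotients of every finitely generated group that virtually embeds in a right-angled Artin group.

## 1. Introduction

Let $G$ be a group with a finite symmetric generating set, word length $|\cdot|$ and balls $B_n$. Let $\mu$ be a probability measure on $G$. We call $\mu$ *admissible* if its support generates $G$ as a semigroup and $\sum_g\mu(g)|g|<\infty$.

A quotient $H$ of $G$ inherits balls $B_n^H$ and a measure $\mu_H$. Put
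$$
v(H)=\lim_n\frac{\log|B_n^H|}{n},\qquad
h(H,\mu)=\lim_n\frac{\operatorname{Ent}(\mu_H^{*n})}{n},\qquad
\rho(H,\mu)=\lim_n\mu_H^{*2n}(1)^{1/2n}.
$$
Here $\operatorname{Ent}$ is Shannon entropy, and $\rho$ is considered only for symmetric $\mu$. The numbers $e^{v}$, $h$ and $\rho$ are the growth rate, the asymptotic entropy and the spectral radius. We determine which values they take.

### Previous results

*Growth.* Which numbers are growth rates of groups? This problem was studied by Grigorchuk and de la Harpe [GH] and by Erschler [E]. With the number of generators unrestricted, growth rates are dense in $[1,\infty)$ [GH]. Erschler proved that 2-generated groups have continuum many growth rates. She noted that $1\le e^v\le 2m-1$ was the only known restriction for $m$ generators.

Shukhov [S] and Ollivier [O] obtained growth rates accumulating at $2m-1$. Ding and Yang [DY] recently obtained such accumulation for quotients of any acylindrically hyperbolic group. The different problem of the growth of *subgroups* of a free group, in the ambient metric, is solved in [LWY, CLWY].

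*Entropy.* Tamuz and Zheng [TZ] asked which values $h(H,\mu)$ takes on quotients of the free group $F_m$. They showed that this set has no isolated points except possibly its maximum. Kassabov and Pak [KP] obtained continuum many values. Bowen [B] realized all Furstenberg entropies of simple random walk on $F_m$ by ergodic stationary actions. As [TZ] explains, this does not settle the question for quotient groups or for boundaries.

*Spectral radius.* Continuum many values and results on the absence of isolated points appear in [KP, TZ]. Finitely presented groups with transcendental spectral radius appear in [BO]. Kassabov and Pak record as open whether every number in $(0,1]$ is the spectral radius of some finitely generated group [KP, §1.3].

To my knowledge, none of these three sets of values was known to contain an interval.

### Results

Let $\mathcal S$ be the class of finitely generated groups having a finite-index subgroup that embeds in a finitely generated right-angled Artin group (RAAG). It contains, for example, the finitely generated virtually free groups and the surface groups.

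**Theorem A.** *Let $G\in\mathcal S$, with any finite generating set.*

1. *For every $t\in[0,v(G)]$ there is a quotient $H$ of $G$ with $v(H)=t$.*
2. *For every admissible $\mu$ and every $t\in[0,h(G,\mu)]$ there is a quotient $H$ with $h(H,\mu)=t$.*
3. *For every symmetric $\mu$ and every $t\in[\rho(G,\mu),1]$ there is a quotient $H$ with $\rho(H,\mu)=t$.*

*In each case $H$ can be chosen residually finite, with $G\to H$ injective on any prescribed finite set.*

**Corollary B.** *Let $m\ge2$ and $k\ge3$.*

1. *The set of growth rates of groups with $m$ marked generators is $[1,2m-1]$. In particular, every real number $\ge1$ is a growth rate.*
2. *For admissible $\mu$ on $F_m$, the asymptotic entropies of the quotients of $F_m$ form the interval $[0,h(F_m,\mu)]$. So do the Furstenberg entropies of the $(F_m,\mu)$-boundaries.*
3. *The set of spectral radii of simple random walks on $k$-regular Cayley graphs is $[2\sqrt{k-1}/k,\,1]$. In particular, every number in $(0,1]$ is a spectral radius.*

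### Method

The starting point is Ollivier's locality principle [O, Appendix]. In a hyperbolic group an element has few nearly geodesic factorizations. As a result, a lower bound on growth can be certified on a single ball, uniformly over a family of quotients.

In §3 we prove a version of this principle for actions on products of trees, by Haagerup's method [H]. (Uniform rapid decay is used for a related purpose in [BO].) It replaces a group in $\mathcal S$ by a quotient that virtually embeds in a product of free groups, with almost no change in the three invariants. It also reduces the growth problem to the entropy problem.

We then descend from such a quotient in arbitrarily small steps. For growth and entropy we use diagonal products of groups of small growth, as in [KP, TZ]. The main new point is that these small groups jointly carry *all* of the entropy (§§4–5). For the spectral radius we add commutation relations one orbit at a time and control each step by percolation (§6). All intermediate groups stay in $\mathcal S$, so the procedure can be iterated to reach an exact value (§7).

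## 2. Preliminaries

Let $\mathcal P\subset\mathcal S$ be the class of finitely generated groups that virtually embed in a finite direct product of free groups. Both classes are closed under finitely generated subgroups, finite direct products and finite-index overgroups. Their members are residually finite, because RAAGs are.

For $f\in\ell^1(G)$ and a quotient $H$, write $\|f\|_H$ for the norm of convolution by the image of $f$ on $\ell^2(H)$. For symmetric $\mu$ we have
$$\rho(H,\mu)=\|\mu\|_H=\sup_n\mu_H^{*2n}(1)^{1/2n},$$
and this equals $1$ when $H$ is amenable [Ke].

Let $\mu$ be admissible, and let $(X_n)$ be the right $\mu$-random walk on $G$ started at $1$. A function is *harmonic* if $f(g)=\sum_s\mu(s)f(gs)$ for all $g$. Let $\mathcal J_H$ be the $\sigma$-algebra generated by the limits $\lim_n f(X_n)$, where $f$ is bounded, harmonic and factors through $H$. All $\sigma$-algebras are taken modulo null sets. We use the following standard results.

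**(F1)** $\operatorname{Ent}(\mu)<\infty$ and $h(H,\mu)\le v(H)\sum_g\mu(g)|g|$ [Gu].

**(F2)** Almost surely $-\frac1n\log\mu^{*n}(X_n)\to h(G,\mu)$. If $h(H,\mu)=0$, then bounded harmonic functions on $H$ are constant. Moreover,
$$\operatorname{Ent}(X_n\mid\mathcal J_H)=\operatorname{Ent}(X_n)-n\,h(H,\mu).$$
See [KV]. The formula reduces to the case $H=G$, since $X_n$ and $\mathcal J_H$ are conditionally independent given the image of $X_n$ in $H$.

**(F3)** If $G$ is free and nonabelian, then $X_n$ converges almost surely to an infinite reduced word $\xi\in\partial G$, and $\mathcal J_G=\sigma(\xi)$ [Ka].

**(F4)** Let $K\le G$ have finite index, and let $\nu$ be the law of the walk at its first return to $K$. Then $h(K,\nu)=[G:K]\,h(G,\mu)$ [HLT]. The measure $\nu$ is admissible on $K$; its first moment is finite by Wald's identity.

**(F5)** An irreducible random walk on $\mathbb Z^r$ with $r\ge3$ is transient [Sp].

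The invariants $v$, $h$ and $-\log\rho$ do not increase under quotients, and are unchanged when the kernel is finite.

**Lemma 2.1.** *Let $N_1\le N_2\le\cdots$ be normal subgroups of $G$ with union $N$. If $I$ is any of $v$, $h$, $-\log\rho$, then $I(G/N)=\lim_k I(G/N_k)$.*

*Proof.* By subadditivity $I=\inf_n I_n$, where $I_n(H)$ is respectively
$$\tfrac1n\log|B_n^H|,\qquad \tfrac1n\operatorname{Ent}(\mu_H^{*n}),\qquad -\tfrac1{2n}\log\mu_H^{*2n}(1).$$
For fixed $n$, the numbers $I_n(G/N_k)$ decrease to $I_n(G/N)$. For entropy this is dominated convergence applied to $-\sum_g\mu^{*n}(g)\log\mu^{*n}(gN_k)$; the other two cases are immediate. Now interchange the infima over $n$ and $k$. ∎

## 3. Locality

The hypotheses of the next lemma concern only a finite set, while its conclusion concerns the whole regular representation.

**Lemma 3.1.** *Let a group $\Lambda$ act on trees $T_1,\dots,T_p$ with base vertices $o_i$. Let $U\subset\Lambda$ be finite, with $d(o_i,uo_i)\le L$ for all $u\in U$ and all $i$. Suppose that for any distinct $u,u'\in U$ there is a tree $T_i$ in which $u'u^{-1}$ fixes no vertex. Then every $f$ supported on $U$ satisfies*
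$$\|f\|_\Lambda\le(L+1)^{2p}\|f\|_2 .$$

*Proof.* It suffices to bound $\sum_{g,u}\alpha(g)f(u)\beta(gu)$ for $f\ge0$ and nonnegative unit vectors $\alpha,\beta\in\ell^2(\Lambda)$.

For a pair $(g,u)$, let $y_i$ be the median of $g^{-1}o_i,\ o_i,\ uo_i$, and put $z_i=u^{-1}y_i$. The *type* of the pair is the list of distances $d(o_i,y_i)$, $d(o_i,z_i)$. There are at most $(L+1)^{2p}$ types. Fix one.

The vertex $y_i$ lies on both $[o_i,g^{-1}o_i]$ and $[o_i,uo_i]$, at a prescribed distance from $o_i$. So $y=(y_i)$ is determined by $g$ alone, and also by $u$ alone. Likewise $z=(z_i)$ is determined by $gu$ alone, and also by $u$ alone. Since $uz=y$, the hypothesis shows that $u\mapsto(y(u),z(u))$ is injective.

Let $\alpha_y$ be the restriction of $\alpha$ to the elements $g$ that determine $y$, and define $\beta_z$ similarly. By Cauchy–Schwarz, the pairs of our type contribute at most
$$\sum_u f(u)\,\|\alpha_{y(u)}\|_2\|\beta_{z(u)}\|_2\le\|f\|_2\Big(\sum_{y,z}\|\alpha_y\|_2^2\|\beta_z\|_2^2\Big)^{1/2}\le\|f\|_2.\qquad∎$$

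**Proposition 3.2.** *Let $G\in\mathcal S$. There are a constant $C$ and quotients $H_\ell\in\mathcal P$ of $G$, for $\ell\ge2$, such that*
$$\|f\|_{H_\ell}\le\ell^{C}\|f\|_2\qquad\text{for every } f \text{ supported on } B_\ell\subset G. \tag{1}$$

*Proof.* Choose a finite-index normal subgroup $K$ of $G$ contained in a RAAG $W$ with vertex set $V$. For $x\in V$, let $W_x$ be the subgroup generated by $V\setminus\{x\}$, and $L_x$ the subgroup generated by the neighbours of $x$. Then $W$ is the HNN extension
$$W=\langle W_x,\,x\mid [x,c]=1\ \ (c\in L_x)\rangle .$$

Let $D=(K\cap B_{2\ell})\setminus\{1\}$. For $g\in D$, take a shortest word over $V^{\pm1}$ representing a conjugate of $g$ in $W$, and a generator $x$ occurring in it. Write this word cyclically as $x^{\epsilon_1}b_1\cdots x^{\epsilon_r}b_r$, with $\epsilon_j=\pm1$ and $b_j\in W_x$. By minimality, $b_j\notin L_x$ whenever $\epsilon_j=-\epsilon_{j+1}$ (indices mod $r$).

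The subgroup $L_x$ is a retract of the residually finite group $W_x$, so it is closed in the profinite topology. For each $x$ we can therefore choose a finite quotient $\overline W_x$ of $W_x$ in which the finitely many elements $b_j\notin L_x$ arising from $D$ stay outside the image $\overline L_x$ of $L_x$. The group $W$ maps onto the virtually free group
$$E_x=\langle \overline W_x,\,x\mid [x,c]=1\ \ (c\in\overline L_x)\rangle .$$
Let $T_x$ be the Bass–Serre tree of $E_x$. Each generator in $V$ moves its base vertex by at most $1$. By Britton's lemma, each $g\in D$ acts hyperbolically on some $T_x$.

Let $N$ be the normal core in $G$ of the kernel of $K\to\prod_xE_x$, and put $H_\ell=G/N$. The group $K/N$ embeds in a finite product of virtually free groups, so $H_\ell\in\mathcal P$. Since $N\cap D=\emptyset$, the ball $B_\ell$ injects into $H_\ell$.

For $t$ in a fixed transversal of $K$, put $U_t=(B_\ell\cap Kt)t^{-1}$. Its elements have $V$-length at most $C'\ell$, with $C'$ independent of $\ell$. For distinct $u,u'\in U_t$ we have $u'u^{-1}\in D$. So Lemma 3.1 applies to the image of $U_t$ in $K/N$. Splitting $f$ over the cosets of $K$ gives
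$$\|f\|_{H_\ell}\le[G:K]\,(C'\ell+1)^{2|V|}\,\|f\|_2.\qquad∎$$

Let $u_\ell$ be the uniform probability measure on $B_\ell$.

**Corollary 3.3.** *The quotients $H_\ell$ satisfy:*

1. *$h(H_\ell,u_\ell)\ge \ell\,v(G)-2C\log\ell$;*
2. *$\sup_\ell h(H_\ell,\mu)=h(G,\mu)$ for admissible $\mu$;*
3. *$\inf_\ell\rho(H_\ell,\mu)=\rho(G,\mu)$ for symmetric $\mu$.*

*Proof.* We use a variant of Avez's inequality. If $\nu,\sigma$ are probability measures, $\nu$ has finite entropy and $\nu\ge c\sigma$, then
$$h(H,\nu)\ge-2c\log\|\sigma\|_H. \tag{2}$$
To see this, write $\nu=c\sigma+(1-c)\sigma'$ and condition on which of the first $n$ steps use $\sigma$. If $j$ of them do, the conditional law of the position in $H$ has $\ell^2$-norm at most $\|\sigma\|_H^j$. By Jensen's inequality its entropy is at least $-2j\log\|\sigma\|_H$. Conditioning does not increase entropy, and $j$ has mean $cn$. This proves (2).

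For part 1, take $\nu=\sigma=u_\ell$ and use (1), together with $\|u_\ell\|_2^{-2}=|B_\ell|\ge e^{\ell v(G)}$.

For part 2, fix $a<h(G,\mu)$ and put $U=\{g\in B_{n^2}:\mu^{*n}(g)\le e^{-an}\}$. By (F2) and the finite first moment, $c_n=\mu^{*n}(U)\to1$. Let $\sigma$ be $\mu^{*n}$ conditioned on $U$, so that $\|\sigma\|_2^2\le e^{-an}/c_n$. By (1) and (2),
$$n\,h(H_{n^2},\mu)=h(H_{n^2},\mu^{*n})\ge c_n(an+\log c_n-4C\log n).$$
Divide by $n$ and let $n\to\infty$.

For part 3, choose $d\ge 2$ with $\mu(B_d)\ge1-\varepsilon$, and let $f$ be the restriction of $\mu$ to $B_d$. By self-adjointness and (1),
$$\|f\|_{H_{nd}}^n=\|f^{*n}\|_{H_{nd}}\le(nd)^C\|f^{*n}\|_2\le(nd)^C\rho(G,\mu)^n .$$
Thus $\rho(H_{nd},\mu)\le(nd)^{C/n}\rho(G,\mu)+\varepsilon$. Let $n\to\infty$ and then $\varepsilon\to0$. ∎

## 4. Quotients of small growth see the whole boundary

The following lemma is essentially in [GH]. We include the short proof.

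**Lemma 4.1.** *For every $\eta>0$ there is a nonamenable group $A\in\mathcal P$ with generators $a_1,\dots,a_4$ for which $v(A)\le\eta$.*

*Proof.* Let $\Gamma=\langle a\rangle*\{1,b,c,d\}=\mathbb Z/2*(\mathbb Z/2)^2$, a virtually free group. Define $\psi:\Gamma\to\Gamma^2\rtimes\operatorname{Sym}(2)$ by sending $a$ to the transposition and
$$b\mapsto(a,c),\qquad c\mapsto(a,d),\qquad d\mapsto(1,b).$$
Iterating gives homomorphisms $\psi_n:\Gamma\to\Gamma^{2^n}\rtimes\operatorname{Sym}(2^n)$ with increasing kernels. Put $A_n=\psi_n(\Gamma)\in\mathcal P$.

The second coordinates of the images of $b,c,d,aba$ generate $\Gamma$. By induction, a finite-index subgroup of $A_n$ maps onto $\Gamma$. So $A_n$ is nonamenable.

The recursion defines an action of $\Gamma$ on the binary rooted tree. Its image is the first Grigorchuk group $\mathfrak G$, in which $a,b,c,d$ are nontrivial and which has $v(\mathfrak G)=0$ [Gr]. Each coordinate of $\psi(g)$ has length at most $(|g|+1)/2$. So for large $n$ all coordinates of $\psi_n(g)$ have length at most $1$. Hence $g$ is trivial in $\mathfrak G$ exactly when $\psi_n(g)=1$ for large $n$. By Lemma 2.1, $v(A_n)\to0$. ∎

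**Proposition 4.2.** *Let $F$ be free with basis $x_1,\dots,x_r$, where $r\ge5$. Let $\nu$ be admissible on $F$, and let $\xi\in\partial F$ be the limit of the $\nu$-random walk. For every $\eta>0$ there is a countable family of quotients $D\in\mathcal P$ of $F$, each with $v(D)\le\eta$, such that $\xi$ is measurable with respect to $\mathcal B=\bigvee_D\mathcal J_D$.*

*Proof.* Fix $A$ as in Lemma 4.1. Denote the walk by $(X_t)$, and write $\mathbb E_g$ for expectation when it starts at $g$.

**Step 1: the quotients.** Let $N$ be any normal subgroup of $F$. In the Cayley tree of $F$, label the edge from $n$ to $nx_i$ by $a_i$, for $n\in N$ and $1\le i\le4$. Label its reverse by $a_i^{-1}$, and all other edges by $1$. Let $\tau_N(g)\in A$ be the product of the labels along any path from $1$ to $g$. The labelling is $N$-invariant, so
$$\tau_N(ng)=\tau_N(n)\tau_N(g)\qquad(n\in N,\ g\in F). \tag{3}$$

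If $N$ has finite index $q$, define a homomorphism
$$\theta_N:F\to A^{F/N}\rtimes F/N,\qquad \theta_N(g)=\Big(\big(\tau_N(y)^{-1}\tau_N(yg)\big)_{y\in F/N},\ gN\Big).$$
The coordinates are well defined by (3). Put $D_N=\theta_N(F)\in\mathcal P$.

The image of a basis letter or its inverse has at most one nontrivial $A$-coordinate, and that coordinate has length at most $1$. So the lengths of the $A$-coordinates of $\theta_N(g)$ sum to at most $|g|$. For $\varepsilon>0$, choose $c$ with $|B^A_j|\le ce^{(\eta+\varepsilon)j}$ for all $j$. Then
$$|B_n^{D_N}|\le q\,(n+1)^q\,c^q\,e^{(\eta+\varepsilon)n}.$$
Thus $v(D_N)\le\eta$, whatever the index. Our family consists of all these $D_N$.

**Step 2: a closed set of harmonic functions.** Let $\mathcal H$ be the set of harmonic $f:F\to[0,1]$ such that $\lim_tf(gX_t)$ is $\mathcal B$-measurable for every $g\in F$. It contains every harmonic $f:F\to[0,1]$ that factors through some $D_N$.

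We claim that $\mathcal H$ is closed under pointwise limits. Let $f_k\in\mathcal H$ converge to $f$. Then $f$ is harmonic by dominated convergence. Fix $g$, and write $\hat f_k,\hat f$ for the limits along $(gX_t)$. If $Z$ is a bounded function of $X_1,\dots,X_t$, then
$$\mathbb E[Z\hat f_k]=\mathbb E[Zf_k(gX_t)]\longrightarrow\mathbb E[Zf(gX_t)]=\mathbb E[Z\hat f].$$
Such $Z$ are dense in $L^2$, so $\hat f_k\to\hat f$ weakly. The subspace $L^2(\mathcal B)$ is weakly closed, which proves the claim.

**Step 3: harmonic maps.** This step follows Furstenberg's construction of boundary maps. Let $\mathfrak M$ be the compact convex set of finitely additive probability measures on $A$, with the topology of setwise convergence. The group $A$ acts on it by $(am)(E)=m(a^{-1}E)$. There is no fixed point, since $A$ is nonamenable.

Suppose that $F/N$ is residually finite. We claim there is a map $\Phi:F\to\mathfrak M$ such that
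$$\Phi(ng)=\tau_N(n)\Phi(g)\quad(n\in N),\qquad\quad \Phi(\cdot)(E)\in\mathcal H\quad(E\subset A). \tag{4}$$

First let $N$ have finite index. The maps satisfying the first condition form a compact convex subset of $\mathfrak M^F$. It is nonempty: by (3), it contains $g\mapsto\tau_N(g)m$ for any $m\in\mathfrak M$. It is preserved by the continuous affine map $\Phi\mapsto\sum_s\nu(s)\Phi(\,\cdot\,s)$, which therefore has a fixed point by the Markov–Kakutani theorem. This fixed point is harmonic. It factors through $D_N$, because any $n\in\ker\theta_N$ lies in $N$ and has $\tau_N(n)=1$. So (4) holds.

In general, write $N$ as a decreasing intersection of finite-index normal subgroups $N'_k$. Then $\tau_{N'_k}(g)=\tau_N(g)$ for each $g$ and all large $k$. By Step 2, any cluster point of the corresponding maps $\Phi_k$ satisfies (4).

**Step 4: the labels stabilize.** Choose decreasing finite-index normal subgroups $M_k$ of $F$ with trivial intersection, and put $N_k=[M_k,M_k]\subset[F,F]$. Each $F/N_k$ is finitely generated and virtually abelian. It is therefore residually finite, and by (F1) and (F2) its bounded harmonic functions are constant.

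Start the walk at any $g$, and join $1,X_0,X_1,\dots$ by geodesics. By (F5), the projected walk on $F/[F,F]=\mathbb Z^r$ has Green function bounded by some $\gamma<\infty$. Hence the expected number of times $t$ for which $[X_t,X_{t+1}]$ meets $[F,F]$ is at most
$$\gamma\sum_s\nu(s)(|s|+1)<\infty .$$
So almost surely our path visits $[F,F]$ only finitely often. Every edge with a nontrivial label has an endpoint in $[F,F]$. Consequently $\tau_{N_k}(X_t)$ is eventually constant in $t$. Call its final value $\alpha_k$.

For large $k$, none of the finitely many visited points of $[F,F]\setminus\{1\}$ lies in $N_k$. Thus almost surely
$$\alpha_k=\alpha(\xi)\quad\text{for all large }k, \tag{5}$$
where $\alpha(\xi)=a_i$ if $\xi$ begins with $x_i$ for some $i\le4$, and $\alpha(\xi)=1$ otherwise.

**Step 5: identifying the harmonic maps.** Fix $k$, and let $\Phi$ satisfy (4) for $N_k$. The map $\Psi(g)=\tau_{N_k}(g)^{-1}\Phi(g)$ is invariant under left multiplication by $N_k$.

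Fix $E\subset A$. On the event $\alpha_k=a$, the sequence $\Psi(X_t)(E)$ eventually agrees with the bounded martingale $\Phi(X_t)(aE)$. Since $A$ is countable, $\Psi(X_t)(E)$ converges almost surely. The function
$$g\mapsto\mathbb E_g\big[\lim_t\Psi(X_t)(E)\big]$$
is bounded, harmonic and factors through $F/N_k$. It is therefore a constant, say $m_k(E)$. By Lévy's martingale convergence theorem, $\lim_t\Psi(X_t)(E)=m_k(E)$ almost surely, for every starting point. The set function $m_k$ is finitely additive with total mass $1$, so $m_k\in\mathfrak M$.

Applying this to the countably many translates of $E$ gives $\Phi(X_t)(E)\to m_k(\alpha_k^{-1}E)$ almost surely. Hence
$$\Phi(g)(E)=\mathbb E_g\big[m_k(\alpha_k^{-1}E)\big], \tag{6}$$
and this function of $g$ lies in $\mathcal H$.

Let $m$ be a cluster point of $(m_k)$. It is not $A$-invariant, so there are $i\le4$ and $E\subset A$ with $m(a_i^{-1}E)\ne m(E)$. Define $\varphi(\zeta)=m(\alpha(\zeta)^{-1}E)$ for $\zeta\in\partial F$. Pass to a subsequence along which $m_k\to m$ on the five sets $E,a_1^{-1}E,\dots,a_4^{-1}E$. By (5), (6) and Step 2, the function $g\mapsto\mathbb E_g[\varphi(\xi)]$ lies in $\mathcal H$.

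For the walk started at $1$, the limit of this function along $(gX_t)$ is $\varphi(g\xi)$. We conclude that
$$\varphi(g\xi)\text{ is }\mathcal B\text{-measurable for every }g\in F. \tag{7}$$

**Step 6: recovering $\xi$.** Let $\Omega\subset\partial F$ be the set of words containing $x_5x_i$ infinitely often. The translates of $\varphi$ separate the points of $\Omega$. Indeed, let $\zeta\ne\zeta'$ lie in $\Omega$. Choose a prefix $g$ of $\zeta$ that is not a prefix of $\zeta'$, ends in $x_5$, and is followed by $x_i$. Then $g^{-1}\zeta$ begins with $x_i$ and $g^{-1}\zeta'$ begins with $x_5^{-1}$. So $\varphi(g^{-1}\zeta)\ne\varphi(g^{-1}\zeta')$.

Next we check that $\xi\in\Omega$ almost surely. The support of the law of $\xi$ is closed and $F$-invariant, so it is all of $\partial F$. Hence there is $c>0$ such that, for each letter $y\ne x_5^{-1}$, the word $\xi$ begins with $yx_5x_i$ with probability at least $c$.

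Let $\mathcal E_j$ be the event that $x_5x_i$ does not occur in $\xi$ after position $j$. When $|X_t|\ge j$, choosing such a letter $y$ with $X_ty$ reduced shows that
$$\mathbb P(\mathcal E_j\mid X_1,\dots,X_t)\le1-c.$$
Since $|X_t|\to\infty$, Lévy's zero–one law gives $\mathbb P(\mathcal E_j)=0$.

Thus $\zeta\mapsto(\varphi(g\zeta))_{g\in F}$ is an injective Borel map on a Borel set of full measure. By the Lusin–Souslin theorem it has a Borel inverse on its image. By (7), $\xi$ is $\mathcal B$-measurable. ∎

## 5. Quotients of small growth carry all the entropy

**Proposition 5.1.** *Let $G\in\mathcal P$, let $\mu$ be admissible, and let $\delta>0$. There are normal subgroups $N_1,N_2,\dots$ of $G$ with $G/N_i\in\mathcal P$ and $v(G/N_i)\le\delta$, such that*
$$\lim_{k\to\infty}h\big(G/(N_1\cap\dots\cap N_k),\,\mu\big)=h(G,\mu).$$

*Proof.* Choose a normal subgroup $K$ of finite index $q$ in $G$, and an embedding of $K$ in a product of free groups $\Lambda_1\times\dots\times\Lambda_p$ with surjective projections $\pi_j$. After shrinking $K$, we may assume that each $\Lambda_j$ is cyclic or has rank at least $5$. Fix bases, and choose $c\ge1$ with $|\pi_j(g)|\le c|g|$ for all $g\in K$ and all $j$. Let $\nu$ be the first-return measure on $K$, and let $(Y_n)$ be the $\nu$-random walk.

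Apply Proposition 4.2 to each noncyclic $\Lambda_j$, with the measure $(\pi_j)_*\nu$ and $\eta=\delta/(cq)$. List all the resulting quotients of $K$ as $\theta_i:K\to D_i$, $i\ge1$, padding the list with trivial quotients if necessary. Let $N_i$ be the normal core of $\ker\theta_i$ in $G$.

If $t$ runs over a transversal of $K$, the map $g\mapsto(\theta_i(tgt^{-1}))_t$ embeds $K/N_i$ in $D_i^q$. Each coordinate has length at most $c|g|+O(1)$. Hence $G/N_i\in\mathcal P$ and $v(G/N_i)\le qc\eta=\delta$.

Put $M_k=N_1\cap\dots\cap N_k$. The $\sigma$-algebras $\mathcal J_{K/M_k}$ increase to a $\sigma$-algebra $\mathcal B$ containing every $\mathcal J_{D_i}$. By Proposition 4.2 and (F3), $\mathcal B$ contains $\mathcal J_{\Lambda_j}$ for noncyclic $\Lambda_j$. For cyclic $\Lambda_j$, the $\sigma$-algebra $\mathcal J_{\Lambda_j}$ is trivial by (F1) and (F2).

Conditional entropy is continuous along increasing $\sigma$-algebras. So (F2) gives
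$$
\begin{aligned}
n\Big(h(K,\nu)-\lim_kh(K/M_k,\nu)\Big)&=\operatorname{Ent}(Y_n\mid\mathcal B)-\operatorname{Ent}(Y_n\mid\mathcal J_K)\\
&\le\sum_j\operatorname{Ent}(\pi_jY_n\mid\mathcal J_{\Lambda_j})\\
&=\sum_j\big(\operatorname{Ent}(\pi_jY_n)-n\,h(\Lambda_j,\nu)\big)=o(n).
\end{aligned}
$$
Therefore $h(K/M_k,\nu)\to h(K,\nu)$. To finish, apply (F4) to $K\le G$ and to $K/M_k\le G/M_k$, which both have index $q$. ∎

## 6. Raising the spectral radius in small steps

**Proposition 6.1.** *Let $G\in\mathcal P$, let $\mu$ be symmetric, and let $\varepsilon>0$. There is a chain of surjections $G=G_0\to G_1\to\dots\to G_J$ of groups in $\mathcal S$ such that $G_J$ is virtually abelian and*
$$\rho(G_{i+1},\mu)\le\rho(G_i,\mu)+\varepsilon\qquad(0\le i<J).$$

*Proof.* Let $F$ be free on $x_1,x_2$. A finite-index normal subgroup of $G$ embeds in a finite power of $F$. By the Kaloujnine–Krasner embedding we may therefore assume that
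$$G\le F^n\rtimes\operatorname{Sym}(n).$$
For $s=(w_1,\dots,w_n;\sigma)\in G$ put $L(s)=\sum_j|w_j|$. By dominated convergence we can choose $\delta\in(0,1)$, and then an integer $R\ge1$, with
$$\sum_s\mu(s)\min\{1,2\delta L(s)\}\le\varepsilon,\qquad(1-\delta)^R\le\delta. \tag{8}$$

**Step 1: a finite graph with walls.** We use the walls of a mod 2 homology cover, as in [AGŠ]. Choose a finite-index normal subgroup $M$ of $F$ such that the Cayley graph $Y_0$ of $F/M$ has girth greater than $2R+3$. Let $M^2$ be the subgroup generated by the squares in $M$. Then $Q=F/M^2$ is finite, and its Cayley graph $Y$ covers $Y_0$. The edges of $Y$ are the pairs $(y,x_j)$, going from the *origin* $y$ to $yx_j$.

For $g\in F$, let $[g]$ be the set of edges of $Y_0$ traversed an odd number of times by the path from $1$ labelled $g$. Since $M/M^2=H_1(Y_0;\mathbb Z/2)$, we have $[g]=[g']$ exactly when $g$ and $g'$ agree in $Q$. So $[z]$ is defined for $z\in Q$.

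If $[z]$ has at most $R$ edges, it contains no cycle. It is then empty or a simple path from $1$ to the image of $z$ in $F/M$, and the label of this path represents $z$. In that case $|z|\le R$ in $Q$. For any $y\in Q$, the symmetric difference $[y]\triangle[yz]$ is a translate of $[z]$. Hence
$$|z|>R\quad\Longrightarrow\quad\#\big([y]\triangle[yz]\big)>R\quad\text{for all }y\in Q. \tag{9}$$

**Step 2: the chain.** Let $Z_0$ be the ball of radius $R$ in $Q$. Choose sets $Z_0\subset Z_1\subset\dots\subset Z_J=Q$, each obtained from the previous one by adding a set $\{z,z^{-1}\}$.

Let $W_i$ be the RAAG generated by the edges of $Y$, in which edges with origins $y,y'$ commute when $y^{-1}y'\in Z_i$. The group $Q$ acts on $W_i$ by translating edges. Every path in $Y$ spells an *edge word* in the generators of $W_i$ and their inverses. Sending $g$ to the edge word and the endpoint of the path from $1$ labelled $g$ defines a homomorphism $F\to W_i\rtimes Q$.

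Let $G_i$ be the image of $G$ in $(W_i\rtimes Q)^n\rtimes\operatorname{Sym}(n)$. Then $G_i\in\mathcal S$, and $G_i$ maps onto $G_{i+1}$. The group $G_J$ is virtually abelian because $W_J$ is abelian.

To see that $G_0=G$, we show that $F\to W_0\rtimes Q$ is injective. A nontrivial element of the kernel would give a nonempty non-backtracking path whose edge word is trivial in $W_0$. By the usual solution of the word problem in a RAAG, this word has a subword $e^{\pm1}we^{\mp1}$ in which every letter of $w$ commutes with $e$. The corresponding subpath stays in the ball of radius $R+1$ about the origin of $e$. By the girth assumption, this ball is a tree. A non-backtracking path in a tree cannot use an edge twice, so we have a contradiction.

**Step 3: percolation.** Fix $i$ and write $Z_{i+1}=Z_i\cup\{z,z^{-1}\}$, where $|z|>R$. Let $\Sigma$ be a random set of edges of $Y_0$, each included independently with probability $\delta$.

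Call $y\in Q$ *bad* if $[y]\cap\Sigma=[yz]\cap\Sigma$. By (8) and (9), this has probability at most $\delta$. Call an edge of $Y$ *open* if its projection to $Y_0$ is not in $\Sigma$ and its origin is not bad. Each edge is open with probability at least $1-2\delta$.

Along a path of open edges, the set $[\,\cdot\,]\cap\Sigma$ is constant. Such a path cannot contain edges with origins $y$ and $yz$, since $y$ would then be bad. Its edges therefore span the same full subgraph in the defining graphs of $W_i$ and $W_{i+1}$. A full subgraph generates an embedded copy of its own RAAG. Thus:

$(*)$ *If the edge word of an open path is trivial in $W_{i+1}$, then it is trivial in $W_i$.*

**Step 4: comparing operators.** Let $g\in G_{i+1}$ have image $(y_1,\dots,y_n;\pi)$ in $Q^n\rtimes\operatorname{Sym}(n)$, and let $s=(w_1,\dots,w_n;\sigma)\in G$. The step $(g,s)$ traces $n$ paths in $Y$, of total length $L(s)$: the $j$-th starts at $y_j$ and is labelled $w_{\pi^{-1}(j)}$. Call the step *open* if all these paths are open. The step $(gs,s^{-1})$ traces the same paths backwards. So
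$$P_\Sigma f(g)=\sum_{s\in G}\mu(s)\,\mathbf 1_{\{(g,s)\text{ open}\}}\,f(gs)$$
defines a self-adjoint operator on $\ell^2(G_{i+1})$.

Suppose successive open steps $s_1,\dots,s_{2k}$ lead from $g$ back to $g$. They trace $n$ closed open paths in $Y$. The edge words of these paths represent $Q$-translates of the $W_{i+1}$-coordinates of $s_1\cdots s_{2k}$, so they are trivial in $W_{i+1}$. By $(*)$ they are trivial in $W_i$. Hence $s_1\cdots s_{2k}=1$ in $G_i$.

It follows that the diagonal entries of $P_\Sigma^{2k}$ satisfy
$$P_\Sigma^{2k}(g,g)\le\mu_{G_i}^{*2k}(1)\le\rho(G_i,\mu)^{2k}$$
for all $g$ and $k$. By the spectral theorem, $\|P_\Sigma\|\le\rho(G_i,\mu)$ for every $\Sigma$.

Let $P$ be the Markov operator of $\mu$ on $\ell^2(G_{i+1})$. The matrix $P-\mathbb E P_\Sigma$ is symmetric and has nonnegative entries. By (8) its row sums are at most $\varepsilon$, so its norm is at most $\varepsilon$. Therefore
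$$\rho(G_{i+1},\mu)=\|P\|\le\mathbb E\|P_\Sigma\|+\varepsilon\le\rho(G_i,\mu)+\varepsilon.\qquad∎$$

## 7. Proof of the main results

Let $I$ be one of $v$, $h(\cdot,\mu)$ with $\mu$ admissible, or $-\log\rho(\cdot,\mu)$ with $\mu$ symmetric.

**Lemma 7.1.** *Let $G\in\mathcal S$, $0\le t<I(G)$ and $\varepsilon>0$. Then $G$ has a quotient $H\in\mathcal S$ with $t<I(H)\le t+\varepsilon$.*

*Proof.* Let $H_\ell\in\mathcal P$ be the quotients from Proposition 3.2.

*Entropy.* By Corollary 3.3, we can choose $\ell$ with $h(H_\ell,\mu)>t$. Apply Proposition 5.1 to $H_\ell$, with $\delta$ so small that $\delta\sum_g\mu(g)|g|\le\varepsilon$. Put $E_0=1$ and $E_k=H_\ell/(N_1\cap\dots\cap N_k)$.

The group $E_k$ embeds diagonally in $E_{k-1}\times H_\ell/N_k$. So $E_k\in\mathcal P$, and by (F1),
$$h(E_k,\mu)\le h(E_{k-1},\mu)+h(H_\ell/N_k,\mu)\le h(E_{k-1},\mu)+\varepsilon .$$
The sequence $h(E_k,\mu)$ starts at $0$ and eventually exceeds $t$. Take the first $E_k$ for which it does.

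*Growth.* By Corollary 3.3, we can choose $\ell$ with $h(H_\ell,u_\ell)>\ell t$. Apply Proposition 5.1 to $H_\ell$ and $u_\ell$ with $\delta=\varepsilon$, and define $E_k$ as above. The diagonal embedding gives $v(E_k)\le v(E_{k-1})+\varepsilon$. For large $k$, (F1) gives
$$\ell\,v(E_k)\ge h(E_k,u_\ell)>\ell t.$$
Take the first $E_k$ with $v(E_k)>t$.

*Spectral radius.* By Corollary 3.3, we can choose $\ell$ with $\rho(H_\ell,\mu)<e^{-t}$. Apply Proposition 6.1 to $H_\ell$ with step size $e^{-t}-e^{-t-\varepsilon}$. The chain ends at spectral radius $1$. Take its last member with spectral radius less than $e^{-t}$. ∎

**Proof of Theorem A.** It suffices to realize each $t\in[0,I(G)]$ as a value of $I$. If $t=I(G)$, take $H=G$. Otherwise put $G_0=G$, and choose $n_0$ so that $B_{n_0}$ contains the prescribed finite set.

Suppose we have constructed a quotient $G_n\in\mathcal S$ with $I(G_n)>t$, together with finite quotients $P_0,\dots,P_{n-1}$ of $G_n$. By residual finiteness, choose a finite quotient $P_n$ of $G_n$ into which its ball of radius $n_0+n$ injects. By Lemma 7.1, choose a quotient $G_n'\in\mathcal S$ of $G_n$ with $t<I(G_n')\le t+2^{-n}$.

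Let $G_{n+1}$ be the image of $G_n$ in $G_n'\times P_0\times\dots\times P_n$. It lies in $\mathcal S$ and maps onto each of $P_0,\dots,P_n$. It maps onto $G'_n$ with finite kernel, so
$$t<I(G_{n+1})\le t+2^{-n}.$$

Let $H$ be the direct limit of $G_0\to G_1\to\cdots$. By Lemma 2.1, $I(H)=t$.

Every $P_n$ is a quotient of $H$. A nontrivial element of $H$ of length at most $n$ lifts to a nontrivial element of $G_n$ of length at most $n$, so it survives in $P_n$. Thus $H$ is residually finite. Finally, $B_{n_0}$ injects into $P_0$, and hence into $H$. ∎

**Proof of Corollary B.** Part 1 is Theorem A for $F_m$ with a free basis, for which $e^{v(F_m)}=2m-1$.

For part 2, apply Theorem A to $(F_m,\mu)$. The Poisson boundary of a quotient $H$ is an $(F_m,\mu)$-boundary with Furstenberg entropy $h(H,\mu)$, and no boundary has entropy greater than $h(F_m,\mu)$ [KV].

For part 3, apply Theorem A to simple random walk on the free product of $k$ copies of $\mathbb Z/2$. Its Cayley graph is the $k$-regular tree, which has spectral radius $2\sqrt{k-1}/k$ [Ke]. Requiring injectivity on $B_1$ keeps the Cayley graphs of the quotients simple and $k$-regular. No smaller value occurs, since the tree covers every connected $k$-regular graph. ∎
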